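\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{question}{Question}

\newcommand{\partn}[1]{\par\smallskip\noindent\textbf{#1.}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
\def\cZ{\mathcal{Z}}
\def\sU{\mathscr{U}}
\def\sG{\mathscr{G}}
\def\pA{\mathsf{A}}
\def\pB{\mathsf{B}}
\def\pL{\mathsf{L}}
\def\pR{\mathsf{R}}
\def\pT{\mathsf{T}}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\lt{\rightsquigarrow}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\interior}{int}

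\begin{document}
\title{Typical diffeomorphisms with high emergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Berger's conjecture that super-polynomial emergence is typical, in the sense of Kolmogorov, in an open set of diffeomorphisms. This holds on every closed manifold of dimension at least $3$, for any number of parameters, and in every class $C^r$ with $1\le r\le\infty$. The order of emergence can be made arbitrarily close to its upper bound, the dimension of the manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

In~\cite{N}, Newhouse found open sets of diffeomorphisms whose generic element has infinitely many sinks. No finite list of measures describes the statistics of such a map. To quantify this failure, Berger~\cite{B2} introduced the notion of emergence. Let $M$ be a closed Riemannian manifold with normalized volume $\Leb$. The distance $\dist(\mu,\nu)$ between probability measures on $M$ is the supremum of $\int\phi\,d(\mu-\nu)$ over the $1$-Lipschitz functions $\phi$. For a map $f$ put $\mathbf e_m(p)=\frac1m\sum_{j<m}\delta_{f^j(p)}$. The \emph{emergence} $\cE_f(\eps)$ is the least $N$ for which there are probability measures $\nu_1,\dots,\nu_N$ with
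$$
\limsup_{m\to\infty}\int\min_i\dist(\mathbf e_m(p),\nu_i)\,d\Leb(p)\le\eps .
$$
It is bounded for smooth Axiom~A diffeomorphisms and polynomial in $1/\eps$ for the identity. The \emph{order of emergence} is
$$
\limsup_{\eps\to0}\frac{\log\log\cE_f(\eps)}{|\log\eps|}.
$$
It never exceeds $\dim M$, see~\cite{BBo}. When it is positive, the emergence is super-polynomial.

How common are such systems? A property is \emph{Kolmogorov typical} in an open set $\sU$ of diffeomorphisms if a generic finite parameter family of elements of $\sU$ has it at Lebesgue almost every parameter. Berger conjectured that super-polynomial emergence is typical in some open set of diffeomorphisms \cite[Conjecture~A]{B2}; see \cite{B4} and \cite[\S2.1]{B5} for the program built around this conjecture. Berger and Bochi~\cite{BBo} obtained order~$2$ for Baire generic elements of an open set of surface diffeomorphisms, and high emergence on dense subsets of Newhouse domains is obtained in~\cite{BBi,KNS}. These results do not control the measure of the set of parameters. Berger and Turaev~\cite{BT} proved typicality among symplectic diffeomorphisms, where one can start from a persistent elliptic point. A general diffeomorphism has no persistent neutral periodic point.

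Here we prove the conjecture, including the case of $C^\infty$ families.

\begin{maintheorem}
Let $M$ be a closed manifold of dimension $n\ge3$ and let $d\in(0,n)$. There is a non-empty open set $\sU\subset\Diff^1(M)$ with the following property. Let $\cP$ be a compact manifold of positive dimension, possibly with boundary, and let $r\in\{1,2,\dots,\infty\}$. Then for a $C^r$ generic family $(f_a)_{a\in\cP}$ of elements of $\sU$, the order of emergence of $f_a$ is at least $d$ for Lebesgue almost every $a\in\cP$.
\end{maintheorem}

\begin{remark}
A family is of class $C^r$ if $(a,p)\mapsto f_a(p)$ is, and the topology is that of $C^r(\cP\times M,M)$. The set $\sU$ depends neither on $r$ nor on $\cP$, and the generic set is residual among \emph{all} families with values in $\sU$.
\end{remark}

\subsection{Strategy of the proof}
Our starting point is the mechanism by which Bam\'on, Kiwi and Rivera-Letelier~\cite{BKR} obtain robust tangencies in their wild Lorenz like attractors. They use a self-covering region and a class of arcs that reproduces itself: every arc of the class yields another one under a well chosen branch of the dynamics. A fixed point with non-real multipliers then turns a stable manifold into the required direction.

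We apply the first device to arcs of the unstable manifold of a saddle $P$, taken together with their jets with respect to the parameter. For \emph{every} smooth family, every parameter and every order, the arcs whose jets satisfy a suitable bound form a self-reproducing class. Three branches suffice for all orders. This lets us connect $P$ to a fixed point $Q$ with non-real multipliers for most parameters at once. The rotation at $Q$ converts the connection into a homoclinic tangency of $P$ that persists on an open set of parameters.

From such tangencies we build two kinds of objects. The first is a \emph{reservoir}: a saddle-node whose unstable curve contains an arc of $W^s(P)$. An arbitrarily small perturbation releases from it a definite volume, which runs arbitrarily close to $W^s(P)$. The second is a \emph{trap}, a periodic trapping region with prescribed statistics. Once the reservoir is fixed we create a very large number of traps, and a last perturbation shares the released volume among them.

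\subsection{Notes and references}
The self-covering region is a blender in the sense of Bonatti and D\'{\i}az~\cite{BD}. Blenders for jets of families, called parablenders, are due to Berger, as is their use to stop the unfolding of a tangency \cite{B1,B2,B3}. They are built for a given finite order and apply to an open set of families. In~\cite{BCP}, parablenders are created by perturbation near one parameter, with the help of negative multipliers. We also use a negative multiplier, but Section~\ref{s-covering} involves no perturbation.

Raising the order of a tangency at the cost of a quadratic one is an idea of Gonchenko, Turaev and Shilnikov~\cite{GTS}; we prove the version for families that we need. See~\cite{MT} for recent work on high order tangencies and paratangencies. Our count of separated measures follows~\cite{BBo}. Attractors born from a tangency and whose basins meet $W^u(P)$ are used in~\cite{IS}.

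Our proof needs dimension at least $3$ and uses cut-off functions. It does not give order exactly $n$.

\begin{question}
Is super-polynomial emergence Kolmogorov typical in some open set of surface diffeomorphisms?
\end{question}

\section{Statement of results}\label{s-statements}
We define $\sU$ and state the steps of the proof, indicating where each one is carried out. They are assembled in Section~\ref{s-emergence}.

\subsection{The open set $\sU$}\label{ss-model}
Write points of $\R^n$ as $(x,y,z)\in\R\times\R\times\R^{n-2}$ and put $Y=(y,z)$. We use the maximum norm. Let $\mathbf z$ be the first basis vector of $\R^{n-2}$ and put
$$
J=[-1,1],\qquad Z=[-1,1]^{n-2},\qquad B=J\times[-2,2]\times Z .
$$
Fix an integer $k$ so large that $K=k^{n-1}$ satisfies
\begin{equation}\label{e-K}
K^n>(200^{n-1}K)^d .
\end{equation}
Let $Y_1,\dots,Y_K$ be distinct points of a cubic grid of mesh $1/(10k)$ in $(0,\frac34\mathbf z)+[0,\frac1{10}]^{n-1}$, and let $x_i=\frac12+\frac{2i-1}{4K}$. Consider the affine maps
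\begin{align*}
F_0(x,y,z)&=(-10x,\,-10^{-4}y,\,10^{-6}z),\\
F_\pm(x,y,z)&=\left(10(x\mp\tfrac13),\,\tfrac32y\mp\tfrac34,\,10^{-6}z\pm\tfrac12\mathbf z\right),\\
F_i(x,Y)&=\left(10K(x-x_i),\,Y_i+Y/(100k)\right),\qquad i=1,\dots,K.
\end{align*}
For each letter $i\in\{0,+,-,1,\dots,K\}$, restrict $F_i$ to the slab $B_i\subset B$ where its first coordinate lies in $[-\frac{10}9,\frac{10}9]$.

We add three pieces. Identify $(x,y)$ with $\xi\in\C$, take a point $Q$ far from $B$, and on the unit cube around $Q$ use the map $Q+(\xi,z)\mapsto Q+(2\sqrt{-1}\,\xi,z/2)$. Send a thin box around $\Delta=\{(-\frac34,0)\}\times Z$, by a homothety, to a small box centered at $Q+(0,\frac34\mathbf z)$. Finally, translate a small box centered at $Q+(\frac32,0)$ to one centered at $(0,0,-\frac34\mathbf z)$.

These maps preserve orientation, and they have disjoint domains and disjoint images. By the disc theorem they extend to a compactly supported diffeomorphism of $\R^n$, which we place in a chart of $M$. We let $\sU$ be a small $C^1$ neighborhood of the resulting diffeomorphism. Each $f\in\sU$ has the following objects.
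\begin{enumerate}
\item[1.] A saddle $P$ near the origin, with multipliers $\sigma\approx-10$, $\la\approx-10^{-4}$, and the others near $10^{-6}$. The manifold $W^u_{loc}(P)$ is a graph $Y=\gamma_\emptyset(x)$ over $J$, and $W^s_{loc}(P)$ is a graph $x=X_\infty(Y)$ over $[-2,2]\times Z$.
\item[2.] A saddle $Q$ with two non-real expanding multipliers. The manifold $W^s(Q)$ contains a graph over $Z$ that is $C^1$ close to $\Delta$, still denoted by $\Delta$, and $W^u(Q)$ has a transverse intersection with $W^s(P)$.
\item[3.] A horseshoe coded by the letters $0,1,\dots,K$, with one dimensional unstable direction.
\end{enumerate}

\subsection{Perturbations of families}\label{ss-perturbations}
Until Subsection~\ref{ss-main} we fix an integer $r\ge2$, and \emph{family} means a $C^\infty$ family with values in $\sU$. We work in charts of the interior of $\cP$, and give $\cP$ total measure~$1$.

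To say that a family has a \emph{property} at $a_0$ will mean that the objects involved exist for all $a$ near $a_0$ and depend smoothly on $a$. We usually omit $a$ from the notation. Let $|\pA|(f)$ be the measure of the open set of parameters at which the family $f$ has the property $\pA$, and write $\pA+\pB$ for a conjunction. We write
$$
\pA\lt\pB
$$
if for every family $f$ and every $\eps>0$ there is a family $g$, $\eps$-close to $f$ in the $C^r$ topology, with $|\pB|(g)>|\pA|(f)-\eps$. This relation is transitive. To state a criterion for it, embed $M$ in a Euclidean space.

\begin{lemma}\label{l-vitali}
Suppose that for every family $f$, and almost every $a_0$ at which $f$ has $\pA$, there are radii $\eta_m\to0$ and families $g^m$ over the balls $B(a_0,\eta_m)$ that have $\pB$ almost everywhere and satisfy
\begin{equation}\label{e-rate}
\sup|\partial_a^\alpha\partial_p^\beta(g^m-f)|=o(\eta_m^{\,r-|\alpha|})\qquad\text{for }|\alpha|+|\beta|\le r .
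\end{equation}
Then $\pA\lt\pB$.
\end{lemma}

\begin{proof}
Let $\pi$ be a smooth retraction of a tubular neighborhood onto $M$. Let $\chi$ be a cut-off function supported in the unit ball and equal to $1$ on the ball of radius $1-\eps$. By~\eqref{e-rate}, the families $\pi\big(f+\chi((a-a_0)/\eta_m)(g^m-f)\big)$ converge to $f$ in the $C^r$ topology. The balls for which they are $\eps$-close to $f$ form a Vitali cover. Choose finitely many disjoint ones that cover the set where $\pA$ holds up to measure $\eps$, and perturb on all of them.
\end{proof}

If $g^m\to f$ in the $C^r$ topology over a fixed ball, then~\eqref{e-rate} holds for radii that decrease slowly enough. All our perturbations come from this lemma. So if $\pA$ includes the requirement that $f_a$ lie in a given $C^2$ open set, the same requirement may be added to $\pB$.

Most perturbations \emph{move an arc}. Let $c_a$ be a smooth family of embedded compact arcs and let $\tilde c_a$ be close to it. Extend the displacement $\tilde c_a-c_a$ to a prescribed neighborhood of the arc, by a fixed projection and a fixed cut-off. This gives diffeomorphisms $h_a$ with $h_a\circ c_a=\tilde c_a$, and we replace $f_a$ by $h_a\circ f_a$. If $\tilde c-c$ satisfies the estimates in~\eqref{e-rate}, so does $h\circ f-f$.

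\subsection{Persistent tangencies}
\begin{definition}
Property $\pL$ consists of the following conditions.
\begin{enumerate}
\item[1.] In some chart at $P$ we have $f(x,Y)=(\sigma x,AY)$, where $A$ is block diagonal and acts by $\la$ on the coordinate $y$.
\item[2.] In some chart at $Q$ we have $f(\xi,z)=(\kappa\xi,A'z)$ with $A'$ linear, and $\arg\kappa/\pi$ is irrational for almost every nearby parameter.
\item[3.] In this last chart a piece of $W^s(P)$ is parametrized by $(t,z)\mapsto(\Gamma(t,z),z)$, for $(t,z)$ near $0$, and the plane curve $\Gamma(\cdot,0)$ has non-zero curvature.
\end{enumerate}
Property $\pT_j$ is the existence of an arc $c(t)$ of $W^u(P)$ on which a local defining function of $W^s(P)$ is $O(t^{j+1})$, with $c(0)\neq P$.
\end{definition}

A perturbation supported away from $P$, $Q$ and the heteroclinic orbit in condition~3 preserves $\pL$. It suffices to shrink the charts and to replace marked points by their iterates, which we do without further mention.

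The next definition describes a saddle-node whose unstable curve has an arc inside $W^s(P)$. Let $\varphi_s$ be the time one map of $\dot t=3t^2+s$. Thus $\varphi_0(t)=t/(1-3t)$ maps $[-1,\frac14]$ onto $[-\frac14,1]$. Let $D$ be the closed Euclidean unit ball of $\R^{n-1}$.

\begin{definition}\label{d-reservoir}
A \emph{reservoir} with constant $C$ consists of an integer $q\ge1$ and an embedding $\Theta:[-2,2]\times D\to M$ with Jacobian larger than $1/C$, such that, with $\hat c(t)=\Theta(t,0)$, the following hold.
\begin{enumerate}
\item[1.] The map $F=\Theta^{-1}f^q\Theta=(F^1,F^2)$ sends $[-1,\frac14]\times D$ into the interior of $[-2,2]\times D$ and has $C^2$ norm less than $C$. Moreover $F(t,0)=(\varphi_0(t),0)$ and $\|\partial_uF^2(t,u)\|<\frac12$.
\item[2.] The arc $\hat c([\frac12,1])$ converges uniformly to $P$ under iteration.
\item[3.] The arcs $f^j\hat c([-1,\frac14])$, for $0<j<q$, and $f^j\hat c([\frac12,1])$, for $j>0$, avoid a neighborhood of $\hat c([-1,1])$.
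\end{enumerate}
Property $\pR_C$ is the existence of a reservoir with constant $C$, and $\pR$ means $\pR_C$ for some $C$.
\end{definition}

\begin{theorem}[Tangencies]\label{t-tangencies}
\
\begin{enumerate}
\item[1.] Every family is $C^r$ approximated by families $g$ with $|\pL|(g)$ arbitrarily close to $1$.
\item[2.] $\pL\lt\pL+\pT_1$, and $\pL+\pR_C\lt\pL+\pR_C+\pT_1$.
\item[3.] $\pL+\pT_j\lt\pL+\pT_{j+1}$ for every $j\ge1$.
\end{enumerate}
\end{theorem}

This is proved in Section~\ref{s-tangencies}, from the self-covering property of Section~\ref{s-covering}. In Section~\ref{s-reservoirs} we deduce the following.

\begin{proposition}[Reservoirs]\label{p-reservoir}
$\pL+\pT_r\lt\pL+\pR$.
\end{proposition}

\subsection{Traps}
A \emph{$(\mu,\delta)$-trap} of $f\in\sU$ is a compact set $T$ whose interior meets $W^u(P)$ and such that, for some $q\ge1$,
$$
f^q(T)\subset\interior T\quad\text{and}\quad\dist(\mathbf e_q(p),\mu)<\delta\ \text{ for all }p\in T.
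$$
Its \emph{basin} is $\bigcup_{j\ge0}f^{-j}(\interior T)$. By convexity, every $p$ in the basin satisfies $\limsup_m\dist(\mathbf e_m(p),\mu)\le\delta$. A trap persists under small changes of $f$ and $\mu$, and the volume of its basin is lower semicontinuous. The next result is proved in Section~\ref{s-traps}.

\begin{proposition}[Traps]\label{p-traps}
There is $c_0>0$ such that for every large integer $l$ there are probability measures $\mu_1,\dots,\mu_N$, depending continuously on $f\in\sU$, with the following properties.
\begin{enumerate}
\item[1.] $N\ge\exp(K^{nl}/(20nl))$, and the mutual distances of the $\mu_i$ are at least $4\delta_l$, where $\delta_l=c_0(200^{n-1}K)^{-l}$.
\item[2.] For each $i$ we have $\pL+\pR_C+\pT_1\lt\pL+\pR_C+(\text{there is a $(\mu_i,\delta_l)$-trap})$.
\end{enumerate}
\end{proposition}

The last step is proved in Section~\ref{s-emergence}. The point is that $V$ does not depend on the traps, nor on their number.

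\begin{proposition}[Sharing the volume]\label{p-sharing}
For every $C$ there is $V>0$ with the following property. Given $l$, let $\pA$ be the existence of a $(\mu_i,\delta_l)$-trap for each $i\le N$, and let $\pB$ be the existence of such traps with basins of volume larger than $V/N$. Then $\pL+\pR_C+\pA\lt\pB$.
\end{proposition}

\section{Self-covering property of unstable curves}\label{s-covering}
Fix a family and a parameter, which we take to be $a=0$, and put $f=f_0$. We look for an itinerary in the letters $0,+,-$ along which the $y$ direction is expanded while the $r$-jets of the pieces of $W^u(P)$ stay bounded. Constants in this section depend on the family.

\subsection{Unstable curves}
A \emph{u-curve} is the graph of a smooth map $\gamma=(\gamma^y,\gamma^z):J\to[-1,1]\times Z$ with $|\gamma'|\le\frac1{100}$. The letter $0$ is always \emph{allowed} for $\gamma$, and the letter $\pm$ is allowed if $\pm\gamma^y(0)>-\frac1{10}$. So at least one of $+$ and $-$ is allowed. If $i$ is allowed, the image of the part of the curve in $B_i$ contains a u-curve. We denote by $\psi:J\to J$ the map taking the abscissa of a point of the new curve to that of its preimage. It satisfies $|\psi'|\le\frac19$.

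Let $\cW$ be the set of finite words whose letters are successively allowed, starting from $\gamma_\emptyset$. For $w\in\cW$ we get a curve $\gamma_w(a,\cdot)\subset W^u(P)$, defined for $a$ near $0$. If $f_a=(f^x_a,f^Y_a)$, then
\begin{equation}\label{e-graph}
\gamma_{wi}\big(a,f_a^x(x,\gamma_w(a,x))\big)=f_a^Y(x,\gamma_w(a,x)).
\end{equation}
We write $\gamma_w$ for $\gamma_w(0,\cdot)$. The action of $Df$ on normal vectors is given by the matrix function $L=\partial_Yf^Y-\gamma_{wi}'\,\partial_Yf^x$ on $J$, where the derivatives of $f$ are evaluated at $(\psi,\gamma_w\circ\psi)$. It is close to the diagonal matrix by which $F_i$ acts on $Y$.

We transport a normal field by the rule $e_{wi}=L\cdot(e_w\circ\psi)$, and write
$$
e_w=v(w)\,E_w\cdot(1,\theta_w),\qquad v(w)\in\R,\quad E_w>0,\quad E_w(0)=1,\quad|\theta_w|\le\tfrac1{100}.
$$
The slope $\theta_{wi}$ is obtained from $\theta_w\circ\psi$ by the projective action of $L$, which contracts by a factor less than $\frac12$. Let $\ell$ be the $y$ component of $L\cdot(1,\theta_w\circ\psi)$. It is close to $-10^{-4}$ if $i=0$, and to $\frac32$ otherwise. With $c(w,i)=v(wi)/v(w)$ and $\phi_w=E_w'/E_w$, we have
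\begin{equation}\label{e-E}
c(w,i)E_{wi}=\ell\cdot E_w\circ\psi,\qquad\phi_{wi}=\psi'\cdot\phi_w\circ\psi+\ell'/\ell .
\end{equation}
For the empty word we put $v(\emptyset)=1$, and take for $\theta_\emptyset$ and $\phi_\emptyset$ the fixed points of these contractions for the letter $0$. Then $c(\emptyset,0)=\la$. Put $h_0(w)=(\gamma_w,\theta_w,\phi_w)$, with the uniform norm.

\begin{lemma}\label{l-base}
\
\begin{enumerate}
\item[1.] The set $h_0(\cW)$ is bounded in $C^\infty$. In particular, uniform and $C^\infty$ convergence coincide on it.
\item[2.] $h_0(w0^m)\to h_0(\emptyset)$ as $m\to\infty$, uniformly in $w$.
\item[3.] The numbers $|c(w,i)|^{\pm1}$ are bounded. If $u$ has only letters $\pm$, then $|v(wu)/v(w)|\ge\mathrm{const}\cdot(1.4)^{|u|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\gamma_w$, $\gamma_w'$ and $\theta_w$ are bounded. On differentiating the recursions, each further derivative $h$ of $\gamma$, of $\theta$ or of $\log E$ satisfies $h_{wi}=\rho\cdot h_w\circ\psi+b$ with $|\rho|\le\frac12$. Here $b$ is bounded in terms of lower derivatives of the same function and of derivatives of the preceding functions. Part~1 follows by induction. The same bounds, along iterates of the letter $0$, show that $\theta_\emptyset$ and $\phi_\emptyset$ are smooth.

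The letter $0$ contracts the distance between u-curves. Hence $\gamma_{w0^m}$ converges, and so do the coefficients of the contraction defining $\theta$. Thus $\theta_{w0^m}$ converges, and then likewise $\phi_{w0^m}$. Part~3 follows from~\eqref{e-E}, since the functions $E_w^{\pm1}$ are uniformly bounded.
\end{proof}

\subsection{Jets with respect to the parameter}
For a multi-index $\alpha$ with $1\le|\alpha|\le r$, write
$$
\partial_a^\alpha\gamma_w(0,\cdot)=t_w\,E_w\cdot(1,\theta_w)+(0,\zeta_w),
$$
where $t_w$ and $\zeta_w$ are functions on $J$. With $m=r+1-|\alpha|$, form the list
$$
\zeta_w,\ \zeta_w',\ \dots,\ \zeta_w^{(m)},\ E_wt_w',\ \dots,\ E_wt_w^{(m)},\ t_w(0).
$$
Concatenate these lists in order of increasing $|\alpha|$, and call the entries $h_1(w),\dots,h_{l_*}(w)$. The \emph{level} $l$ is \emph{central} if $h_l$ is one of the numbers $t_w(0)$, and \emph{contracting} otherwise. Put $\|w\|_l=\max_{1\le j\le l}\sup|h_j(w)|$ and $\|w\|_0=0$. A function of $w$ is \emph{$l$-regular} if it is bounded on each set $\{\|w\|_l\le R\}$ and depends continuously on $(h_0(w),\dots,h_l(w))$.

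\begin{lemma}\label{l-triangular}
For each $l\ge1$ we have $h_l(wi)=A_lh_l(w)+b_l$, where $b_l$ is $(l-1)$-regular. If $l$ is central, then $A_l=c(w,i)$. Otherwise $A_lh=\rho\cdot h\circ\psi$, where $\rho$ is $0$-regular and $|\rho|\le\frac12$.
\end{lemma}

\begin{proof}
We use induction, so we may assume that $w\mapsto h_j(wi)$ is $j$-regular for $j<l$. Differentiating~\eqref{e-graph} at $a=0$ gives
$$
\partial_a^\alpha\gamma_{wi}=L\cdot(\partial_a^\alpha\gamma_w)\circ\psi+b .
$$
The term $b$ is a polynomial in the derivatives of the family along the curve, and in the functions $(\partial_a^\beta\gamma_w)\circ\psi$ and $\partial_a^\beta\partial_x^j\gamma_{wi}$ with $|\beta|<|\alpha|$ and $j\le|\alpha|-|\beta|$. So $b$ and its first $m$ derivatives are regular with respect to the levels that precede those of $\alpha$. Taking components,
$$
\zeta_{wi}=L_1\cdot\zeta_w\circ\psi+b^1,\qquad t_{wi}=c(w,i)\,t_w\circ\psi+L_2\cdot\zeta_w\circ\psi+b^2,
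$$
where $L_1$, $L_2$ and their derivatives are $0$-regular and $|L_1|\le\frac12$. Differentiating the first equation gives the claim for $\zeta^{(j)}$.

Since $c(w,i)$ does not depend on $x$, the derivatives of the second equation do not involve $t_w$ itself. By~\eqref{e-E} they give the claim for $Et^{(j)}$, with $\rho=\ell\cdot(\psi')^j$. Finally, evaluate the second equation at $0$, and note that $t_w(\psi(0))-t_w(0)$ is an integral of $t_w'$.
\end{proof}

A long stay near $P$ erases the past, in the following sense.

\begin{lemma}\label{l-forget}
Fix $l$, $R$ and $u\in\cW$, and put $w_m=w0^mu$. The following hold as $m\to\infty$, uniformly for $\|w\|_l\le R$.
\begin{enumerate}
\item[1.] Eventually $w_m\in\cW$. Moreover $h_j(w_m)\to h_j(u)$ for $j\le l$, and $v(w_{m+1})/v(w_m)\to\la$.
\item[2.] If $l+1$ is central and $t=h_{l+1}$, then $t(w_m)-\frac{v(w_m)}{v(w)}\,t(w)\to t(u)$.
\end{enumerate}
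\end{lemma}

\begin{proof}
Suppose first that $u=\emptyset$. The words $0$ and $\emptyset$ have the same $h_j$. By induction on $j$ and Lemma~\ref{l-triangular}, the difference $D_m=h_j(w0^m)-h_j(\emptyset)$ satisfies $D_{m+1}=A_jD_m+o(1)$. It is uniformly bounded for each fixed $m$. Since $c(w0^m,0)\to\la$, we have $\|A_j\|\le\frac12$ for large $m$, at central levels too. Hence $D_m\to0$. The quantity in part~2 satisfies the same recursion as $t$, with initial value $0$, so the same argument applies to it. For general $u$, use the continuity of the finitely many remaining steps, and the fact that being allowed is an open condition.
\end{proof}

\subsection{The self-covering property}
\begin{proposition}\label{p-covering}
For each $l\le l_*$ there is $R_l$ with the following property. For every $R$ there is $N$ such that each $w\in\cW$ with $\|w\|_l\le R$ has an extension $w'\in\cW$, by at most $N$ letters, with
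$$
\|w'\|_l\le R_l\quad\text{and}\quad|v(w')|\ge2|v(w)| .
$$
\end{proposition}

Applying this statement repeatedly, we obtain from each $w$ with $\|w\|_l\le R$ an \emph{$l$-ray}: a sequence $w=w_0,w_1,\dots$ of one letter extensions such that, for all $j,m\ge0$,
\begin{equation}\label{e-ray}
\|w_j\|_l\le C\quad\text{and}\quad|v(w_{j+m})|\ge C^{-1}e^{m/C}|v(w_j)| .
\end{equation}
The constant $C$ depends only on $R$. After the first $N$ letters the bound on $\|w_j\|_l$ is independent of $R$.

\begin{proof}
For $l=0$ use letters $\pm$ and Lemma~\ref{l-base}. Assume the statement for $l-1$.

\partn{1} Suppose that $l$ is contracting, and follow an $(l-1)$-ray. After a time bounded in terms of $R$ we have $|b_l|\le b_*$, with $b_*$ independent of $R$. After another such time $|h_l|\le2b_*+1$. Stop at the end of the current extension.

\partn{2} Suppose that $l$ is central and put $t=h_l$. If $t$ is bounded on $\{\|w\|_{l-1}\le R_{l-1}\}$, there is nothing to prove. So assume that it is unbounded there. We will use one word with large $t$ to cancel the value of $t$ at any other word.

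Put $\cZ=\{\|w\|_{l-1}\le R_{l-1}+1\}$. By the induction hypothesis we need only consider $w\in\cZ$. Divide the recursion for $t$ by $v$ and sum along an $(l-1)$-ray $(w_j)$ starting at $w\in\cZ$. We find a constant $C_1\ge1$ such that
\begin{equation}\label{e-drift}
\left|\frac{v(w)}{v(w_j)}\,t(w_j)-t(w)\right|\le C_1\qquad\text{for all }j .
\end{equation}
Put $\Lambda=10^9$, $t_1=4\Lambda C_1$, $t_0=4t_1$ and $\Pi(w)=\max\{|t(w)|,t_0\}$. Choose $u\in\cW$ with $\|u\|_{l-1}\le R_{l-1}$ and such that $T=t(u)$ satisfies $|T|\ge2t_0$.

We claim that every $w\in\cZ$ has an extension $w'\in\cZ$ such that
\begin{equation}\label{e-potential}
\Pi(w')\le\left(1-\tfrac1{2\Lambda}\right)|V|\,\Pi(w),\qquad\text{where }V=v(w')/v(w).
\end{equation}
Moreover $|t(w')|$ is bounded independently of $w$, and the number of added letters is bounded in terms of $|t(w)|$. The claim implies the proposition. In fact, as $\Pi\ge t_0$, after $j$ such extensions $|v|$ has been multiplied by at least $(1-\frac1{2\Lambda})^{-j}t_0/\Pi(w)$.

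\partn{3} If $|t(w)|<t_1$, let $w'$ be the first extension of the ray, given by the induction hypothesis. Then $|V|\ge2$ and $|V|$ is bounded. By~\eqref{e-drift}, $|t(w')|\le|V|(t_1+C_1)\le|V|t_0/2$. This gives the claim.

\partn{4} Suppose that $|t(w)|\ge t_1$. Consider $w'=w_j0^mu$, and denote the corresponding $V$ by $V_{j,m}$. By Lemma~\ref{l-forget} and~\eqref{e-drift} there is $m_0$, independent of $w$ and $j$, such that for $m\ge m_0$ we have $w'\in\cZ$ and
$$
|t(w')-T-Vt(w)|\le C_1|V|+1,\qquad-V_{j,m+1}/V_{j,m}\in[\tfrac12\cdot10^{-4},\,2\cdot10^{-4}].
$$
By~\eqref{e-ray} we can fix $j$, independently of $w$, so that $|V_{j,m_0}|\ge\Lambda|T|/t_1$. The numbers $V_{j,m}$ alternate in sign and tend to $0$. Among the $m\ge m_0$ for which $V_{j,m}t(w)$ and $T$ have opposite signs, take the last one with $|V_{j,m}t(w)|\ge|T|$. It is bounded in terms of $|t(w)|$, and
$$
|T|\le|Vt(w)|\le\Lambda|T|.
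$$
Therefore
$$
|t(w')|\le|Vt(w)|\left(1-\frac1\Lambda+\frac{C_1}{t_1}+\frac1{|T|}\right)\le\left(1-\frac1{2\Lambda}\right)|Vt(w)|\le\Lambda|T| .
$$
Since also $t_0\le|T|/2\le|Vt(w)|/2$, we obtain~\eqref{e-potential}.
\end{proof}

\section{Persistent tangencies}\label{s-tangencies}
Here we prove Theorem~\ref{t-tangencies}. Each step is an application of Lemma~\ref{l-vitali} near a parameter $a_0$, which we take to be $0$.

\subsection{Linear charts}
We prove part~1. The multipliers $\sigma$, $\la$ and $\kappa$ are simple. So there are charts, smooth in $a$, in which the derivatives at $P$ and $Q$ have the required block form. Perturb near $P$ and $Q$ so as to multiply both derivatives by $e^s$ and to add $s$ to $\arg\kappa$. For each $a$, only countably many $s$ give a resonance of order at least $2$ or a rational value of $\arg\kappa/\pi$. By Fubini's theorem, for almost every $s$ neither occurs for almost every $a$.

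Near a parameter without resonances of order at most $r$, the Poincar\'e--Dulac procedure gives polynomial changes of coordinates, smooth in $a$, after which the non-linear terms at $P$ and $Q$ are $O(|p|^{r+1})$. Cutting them off in a ball of radius $\rho$ is a perturbation of $C^r$ size $O(\rho)$.

Finally, take a point of transverse intersection of $W^s(P)$ with the plane $\{z=0\}$ in the chart at $Q$. Precompose $f$ with a diffeomorphism supported near this point, which preserves the plane and adds $s$ to the curvature of the curve of intersection. For all but countably many $s$, the new curvature is non-zero for almost every $a$. \qed

\subsection{Hyperbolic half-orbits}
In the notation of Section~\ref{s-covering}, consider the surfaces
$$
\Sigma_a(x,s)=\big(x,\gamma_\emptyset(a,x)+s\,e_\emptyset(x)\big),
$$
for $|x|<1$ and $s$ small. We only use points with $|x|\le\frac12$ and $s$ near $0$. A point $p$ of $\Sigma_0$ is \emph{$C$-hyperbolic} if along its forward orbit there is an invariant splitting $E^u_j\oplus E^s_j$, with $E^u_0=T_p\Sigma_0$ and angles at least $1/C$, such that
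$$
\|Df^m|E^s_j\|,\ \|Df^{-m}|E^u_{j+m}\|\le Ce^{-m/C}\qquad\text{for }j,m\ge0 .
$$

\begin{lemma}\label{l-continuation}
Given $C$ and a small $\delta>0$, there is a ball $U$ around $a=0$ with the following property. For each $C$-hyperbolic point $p$ and each $a\in U$ there is a unique $p(a)\in\Sigma_a$ whose $f_a$-orbit stays $\delta$-close to the $f$-orbit of $p$. The derivatives of each order of $a\mapsto f_a^j(p(a))$ are bounded on $U$, uniformly in $j$ and $p$. No non-zero vector tangent to $\Sigma_a$ at $p(a)$ has a bounded forward orbit.
\end{lemma}

\begin{proof}
In exponential charts along the orbit of $p$, the equation for a nearby orbit starting on $\Sigma_a$ is a smooth equation in a space of bounded sequences. Its derivatives of each order are uniformly bounded. Its linearization is $u_j-Df\,u_{j-1}=b_j$ for $j\ge1$, with $u_0\in E^u_0$. The unique bounded solution is
$$
u_j=\sum_{1\le i\le j}Df^{j-i}b_i^s-\sum_{i>j}Df^{j-i}b_i^u,
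$$
so the inverse is bounded in terms of $C$. Apply the implicit function theorem. The last assertion expresses the injectivity of the linearization at $p(a)$.
\end{proof}

Fix an $l_*$-ray $(w_j)$ starting at the empty word. Let $p\in W^u_{loc}(P)$ be the point whose itinerary is given by the letters of the ray. Thus $f^j(p)$ lies on $\gamma_{w_j}$; let $x_j$ denote here its abscissa.

\begin{lemma}\label{l-flat}
There is $C$ such that the following hold.
\begin{enumerate}
\item[1.] The point $p$ is $C$-hyperbolic.
\item[2.] If $p(a)=\Sigma_a(x(a),s(a))$, then $s(a)=O(|a|^{r+1})$.
\item[3.] There are $C$-hyperbolic points $p_N\in W^s(Q)$ converging to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
\partn{1} On $B_0\cup B_+\cup B_-$, the cone $\cC^u=\{|\dot z|\le\frac12|(\dot x,\dot y)|\}$ is forward invariant. The cone $\cC^s=\{|(\dot x,\dot y)|\le\frac12|\dot z|\}$ is backward invariant and backward expanded. This gives contracted spaces $E_j^s\subset\cC^s$ of dimension $n-2$. The plane $E^u_j\subset\cC^u$ is spanned by $(1,\gamma'_{w_j})$ and $(0,1,\theta_{w_j})$. In these bases $Df$ is bounded and triangular, with diagonal entries $1/\psi'$ and $\ell$. The products of each of them grow exponentially, by~\eqref{e-E} and~\eqref{e-ray}. So $E^u$ is uniformly expanded.

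\partn{2} For a point $(x,Y)$ put $G_j(a,x,Y)=Y-\gamma_{w_j}(a,x)$. By~\eqref{e-ray} and Lemma~\ref{l-continuation}, the derivatives of order at most $r$ of $a\mapsto G_j(a,f_a^j(p(a)))$ at $0$ are bounded in $j$. On the other hand, $G_j(a,f_a^j\Sigma_a(x,s))$ vanishes for $s=0$, and its $s$-derivative at $(0,x_0,0)$ is $e_{w_j}(x_j)$. Suppose that $\partial^\alpha s(0)\ne0$, with $|\alpha|\le r$ minimal. Then the corresponding derivative equals $\partial^\alpha s(0)\,e_{w_j}(x_j)$, which is unbounded. This is a contradiction.

\partn{3} Let $p_N'\in W^u_{loc}(P)$ have as itinerary $w_N$ followed by an infinite allowed sequence of letters $\pm$. Then $p'_N\to p$, and by the argument in part~1 these points are hyperbolic with a common constant.

Consider the graphs over $Z$ that lie in $B$ and are tangent to $\cC^s$. The preimage of such a graph in $B_+$, or in $B_-$, is another one. Pull $\Delta$ back along the first $m$ letters of the itinerary of $f^N(p_N')$, to get a graph $\Delta_m\subset W^s(Q)$. On $B_\pm$, differences of points that lie in $\cC^u$ remain in it and are expanded by $1.4$. So $\Delta_m$ passes within $O(1.4^{-m})$ of $f^N(p'_N)$. Near this point $f^N(\Sigma_0)$ is a surface tangent to $\cC^u$. Thus for large $m$ it meets $\Delta_m$ at a point $f^N(p_N)$, with $p_N$ as close to $p'_N$ as we wish.

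Along the orbit of $p_N$ take $E^s=TW^s(Q)$. Up to time $N+m$ the two bundles lie in their cones. The expansion of $E^u$ is close to that for $p'_N$ up to time $N$, and is at least $1.4$ per step for the next $m$ steps. At time $N+m$ the plane $E^u$ belongs to a fixed compact set of planes transverse to $\Delta$, so the inclination lemma at $Q$ gives uniform estimates from then on. The three ranges together give a constant independent of $N$.
\end{proof}

\subsection{A persistent connection from $P$ to $Q$}\label{ss-connection}
Write $p_N(a)=\Sigma_a(x_N(a),s_N(a))$. If $\delta$ is small, this point lies in $W^s(Q)$, and there $\Sigma_a$ is transverse to $W^s(Q)$. The maps $p_N(\cdot)$ are bounded in $C^{r+1}(U)$. By the uniqueness in Lemma~\ref{l-continuation}, they converge to $p(\cdot)$ in $C^r(U)$. So by Lemma~\ref{l-flat}, if $\eta_N\to0$ slowly enough, then
\begin{equation}\label{e-sN}
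\sup_{|a|\le\eta_N}|\partial^\alpha s_N|=o(\eta_N^{\,r-|\alpha|})\qquad\text{for }|\alpha|\le r .
\end{equation}

Next we check that the orbits do not return near $p$. Since $Df$ contracts areas on $B_0$, a $C$-hyperbolic orbit spends at most some number $m_1$ of consecutive iterates in $B_0$. In particular $p\ne P$, so $p$ is not periodic. The backward orbit of $p$ lies in the interior of $B_0$. Hence, if $O$ is a small neighborhood of $p$, then $f^j(p_N)\in O$ forces $j\le m_1$. Shrinking $O$ and taking $N$ large excludes $1\le j\le m_1$ as well. By the bounds in Lemma~\ref{l-continuation}, the same holds for $p_N(a)$ with $a$ near $0$, after shrinking $O$ again.

Now move a short arc of $\Sigma_a(\cdot,0)$ around $p$ to $\Sigma_a(\cdot,s_N(a))$, by a perturbation supported in $O$. By~\eqref{e-sN}, Lemma~\ref{l-vitali} applies. The moved arc lies in the new $W^u(P)$, and it meets $W^s(Q)$ at $p_N(a)$ without being tangent to it.

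\subsection{Proof of part 2 of Theorem~\ref{t-tangencies}}\label{ss-rotation}
We start from $\pL$ and the connection just obtained.

\partn{1} In the linear chart at $Q$ we have an arc $c\subset W^u(P)$ with $c(0)=(0,z_0)$ and $c'(0)=(\xi_1,z_1)$, where $\xi_1\neq0$. We may assume that $\arg\kappa/\pi$ is irrational at $a=0$. Take $m\to\infty$ along a sequence for which, at $a=0$, the direction of $\kappa^m\xi_1$ tends to that of $\partial_t\Gamma(0,0)$. On the ball $|a|\le\eta_m=m^{-2}$ the first direction varies by $O(1/m)$. As the curvature is non-zero, on this ball there is a smooth function $t_m$, tending uniformly to $0$, such that
$$
\vartheta=\kappa^m\xi_1/\partial_t\Gamma(t_m,0)
$$
is real. The derivatives of $t_m$ grow at most polynomially in $m$. The germ
$$
t\mapsto\Big(\kappa^{-m}\,\Gamma\big(t_m+\vartheta t,\,(A')^m(z_0+tz_1)\big),\ z_0+tz_1\Big)
$$
is mapped by $f^m$ into the given piece of $W^s(P)$. Its $1$-jet at $t=0$ differs from that of $c$ by a quantity that is exponentially small in $m$, together with its derivatives in $a$. Move $c$ by adding the corresponding affine function of $t$, with support in a small ball around $c(0)$. Then~\eqref{e-rate} holds. After leaving the ball, the new orbit stays close to the forward orbit of $c(0)$ and to the heteroclinic orbit from $Q$ to $P$, so it does not come back. This gives $\pT_1$.

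\partn{2} The two perturbations were supported in arbitrarily small neighborhoods of two points of $W^u(P)\setminus\{P\}$. One lies in $W^s(Q)$, and along the orbit of the other some area grows exponentially. Neither lies in $W^s(P)\cup\{Q\}$. So we can preserve $\pL$. We can also preserve a given homoclinic tangency, and then the new one lies on a different orbit.

Suppose that a reservoir is given, and consider the compact set
\begin{equation}\label{e-protected}
\{P\}\ \cup\bigcup_{0\le j\le q}f^j\hat c([-1,\tfrac14])\ \cup\ \bigcup_{j\ge0}f^j\hat c([\tfrac12,1]).
\end{equation}
Each of its points other than $P$ is forward or backward asymptotic to the periodic orbit of $\hat c(0)$, along which areas are contracted. So this set contains neither of our two points, nor any homoclinic point of $P$. A $C^2$ small perturbation supported away from it preserves $\pR_C$. \qed

\subsection{Proof of part 3 of Theorem~\ref{t-tangencies}}
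By Subsection~\ref{ss-rotation} we may assume that there is a second tangency, on another orbit. We work in the linear chart at $P$. The first tangency is an arc $c(t)=(X(t),Y(t))$ of $W^u(P)$ with $X(t)=\varkappa t^{j+1}+O(t^{j+2})$. For the second, an iterate $f^{n_0}$ maps a point $(x_0,0)$ into $\{x=0\}$, and the first coordinate $G$ of $f^{n_0}$ satisfies $\partial_xG(x_0,0)=0$.

\partn{1} Add $s(t^{j+1},t,0)$ to $c$, and $s((x-x_0)^2+y)$ to $G$. For all but countably many $s$, the numbers $\varkappa$, $y'(0)$, $\partial_x^2G(x_0,0)$ and $\partial_yG(x_0,0)$ become non-zero for almost every $a$. So we may assume that they do not vanish. By the Morse lemma with parameters there is a coordinate change $x=\Xi(w,Y)$, with $\Xi(0,0)=x_0$, in which
$$
G=H(Y)+\epsilon w^2,\qquad\epsilon=\pm1,\quad H(0)=0,\quad\partial_yH(0)\ne0 .
$$

\partn{2} Let $m$ be large and even. All limits below are in the $C^\infty$ topology, including the variable $a$ in a fixed ball. Define $k_m$ by
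$$
H(A^mY(t))-H(A^mY(0))=-\epsilon\la^m\,t\,k_m(t).
$$
Since $\la^{-m}A^m$ tends to the projection on the $y$ axis, $k_m$ converges to a function $k_\infty$ with $k_\infty(0)\ne0$. Reversing $t$ if necessary, assume that $k_\infty(0)>0$. Let $\Omega\neq0$ be the coefficient of $s^{j+1}$ in $\partial_w\Xi(0,0)\sqrt{1+k_\infty(0)s}$, and put
$$
\delta=\big(\la^m\sigma^{-2m}\Omega^2/\varkappa^2\big)^{1/(2j+1)},\qquad\vartheta=\pm(\la^m\delta)^{1/2}.
$$
Both tend to $0$. We choose the sign so that $\sigma^{-m}\vartheta\,\delta^{-j-1}\Omega=\varkappa$. Define
$$
\mu=H(A^mY(0))+\epsilon\vartheta^2,\qquad\hat X(t)=\sigma^{-m}\,\Xi\Big(\vartheta\sqrt{1+tk_m(t)/\delta},\ A^mY(t)\Big).
$$
Then $\mu\to0$, and $G(\sigma^m\hat X(t),A^mY(t))=\mu$ for all $t$ near $0$.

\partn{3} We can write
$$
\hat X(t)=\sigma^{-m}\,\Xi(0,A^mY(t))+\sigma^{-m}\vartheta\,\Omega_m(t/\delta),
$$
where $\Omega_m(s)\to\partial_w\Xi(0,0)\sqrt{1+k_\infty(0)s}$ near $s=0$. By the choice of $\delta$, the Taylor coefficients of $\hat X$ of order at most $j$ tend to $0$, and that of order $j+1$ tends to $\varkappa$. So the Taylor polynomial of degree $j+1$ of $\hat X-X$ tends to $0$.

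Move $c$ by adding this polynomial to $X$. Replace $G$ by $G-\mu$, using a translation near $f^{n_0}(x_0,0)$. The orbit of the moved point stays close to the two homoclinic orbits, and passes once through each of the two supports. After $m+n_0$ iterates the first coordinate of the moved arc is $O(t^{j+2})$. This is $\pT_{j+1}$. \qed

\section{Reservoirs}\label{s-reservoirs}
We construct a reservoir, and then estimate the volume that crosses it when the saddle-node disappears.

\subsection{Proof of Proposition~\ref{p-reservoir}}
In the linear chart at $P$, let $(X(t),Y(t))$ be the tangent arc, with $X=O(t^{r+1})$. Cutting $X$ off near $t=0$ is a $C^r$ small perturbation. After rescaling $t$ we get an arbitrarily short arc $c(t)=(0,Y(t))$, $t\in[-2,2]$, of $W^u(P)$. For some $n_0$ we have $c(t)=f^{n_0}(x(t),0)$.

Choose a smooth function $\hat x$ on $[-2,2]$, equal to $x\circ\varphi_0$ on $[-1,\frac14]$ and to $0$ on $[\frac12,1]$. For large $m$ put $q=m+n_0$ and
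$$
\hat c(t)=(\sigma^{-m}\hat x(t),Y(t)).
$$
For $t\in[-1,\frac14]$ we have $f^q\hat c(t)=f^{n_0}(x(\varphi_0(t)),A^mY(t))$. As $m\to\infty$, both $f^q\circ\hat c$ and $\hat c\circ\varphi_0$ converge to $c\circ\varphi_0$, in the $C^\infty$ topology in $(a,t)$. Move the first of these arcs to the second, with support in a fixed small neighborhood of $c$. The arcs in condition~3 of Definition~\ref{d-reservoir} avoid this neighborhood. So the new map $g$ satisfies $g^q\circ\hat c=\hat c\circ\varphi_0$, as well as conditions~2 and~3.

Since $|\sigma\la|<1$, the norm of $\Lambda^2Dg^q$ along the arc tends to $0$ with $m$. The derivative tangent to the arc stays bounded from below. Hence the derivative induced on the normal bundle tends to $0$. Fix a large $m$ and let $\Theta$ parametrize a sufficiently thin tubular neighborhood of $\hat c$. Then condition~1 holds for some $C$. \qed

\subsection{Passage through the reservoir}
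\begin{lemma}\label{l-transit}
For every $C$ there is $V_0>0$ with the following property. Let $s>0$ be small, and let $F$ be as in condition~1 of Definition~\ref{d-reservoir}, with $\varphi_s$ in place of $\varphi_0$. Then for every interval $I\subset[0.6,0.9]$, the set of points having an iterate in $I\times\{|u|\le2^{-j_s}\}$ has volume at least $V_0|I|$. Here $j_s$ depends only on $s$, and $j_s\to\infty$ as $s\to0$.
\end{lemma}

\begin{proof}
Put $\omega=3t^2+s$ and use the time coordinate $\tau(t)=\int_{-1}^tdt/\omega$. As $|d\omega^{-1/2}/d\tau|\le\sqrt3$, we have $1/\omega\le3(1+\tau)^2$. In the coordinates $(\tau,u)$, the first component of $F$ is $\tau+1+E(\tau,u)$ with $E(\tau,0)=0$. As long as $(1+\tau)^4|u|$ is small,
$$
|E|+|\partial_\tau E|\le C'(1+\tau)^4|u|,\qquad|\partial_uE|\le C'(1+\tau)^2,\qquad|\partial_\tau F^2|\le C'|u|,
$$
where $C'$ depends only on $C$.

Consider an orbit $(\tau_j,u_j)$ with $\tau_0\in[1,3]$ and $|u_0|\le\delta$. If $\delta$ is small in terms of $C$, these inequalities give by induction, while the orbit is defined,
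$$
|u_j|\le2^{-j}\delta,\quad|\tau_j-\tau_0-j|\le\tfrac1{100},\quad\Big|\frac{\partial\tau_j}{\partial\tau_0}\Big|\le2,\quad\Big|\frac{\partial u_j}{\partial\tau_0}\Big|\le4C'\delta j2^{-j}.
$$
The interval $\tau([0.55,0.95])$ has length less than $1$. Choose an integer $j_s$ such that its translate by $-j_s$ lies in $[1,3]$. Then $j_s\to\infty$. Note that $\omega\le4$ on $[-1,1]$ and that $\varphi_s(\frac14)>1$. So for $\tau_0$ in this translate the orbit is defined up to time $j_s$, and for each $u_0$ the image of the map $\tau_0\mapsto\tau_{j_s}$ contains $\tau([0.6,0.9])$. This map is $2$-Lipschitz, so the preimage of $\tau(I)$ has measure at least $|I|/8$. As $\omega$ is bounded from below for $\tau\in[1,3]$, Fubini's theorem gives the result.
\end{proof}

\section{Traps with prescribed statistics}\label{s-traps}
Here we prove Proposition~\ref{p-traps}. Fix an integer $H$ with $3^H\ge(20K)^3$ and put $\theta=1/(2+2H)$.

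\subsection{Separated measures}
On each of $B_1,\dots,B_K$, the map $f$ expands distances by at most $20K$ and contracts them by at most $200k$. These slabs are a definite distance apart, and so are their images. The itineraries of period $nl$ in the letters $1,\dots,K$ define $K^{nl}$ periodic points. Two of these itineraries differ at some time in $[-(n-1)l,l)$. So the points are at mutual distances at least $\eps_l=c_1(200^{n-1}K)^{-l}$, where $c_1>0$ is independent of $l$ and of $f\in\sU$.

Choose $S=\lfloor K^{nl}/(2nl)\rfloor$ disjoint pairs of these periodic orbits. A string in $\{0,1\}^S$ selects one orbit from each pair. By Hoeffding's inequality, a Hamming ball of radius $S/4$ contains at most a proportion $e^{-S/8}$ of all strings. So there are $N\ge e^{S/8}$ strings that differ pairwise in at least $S/4$ places.

Let $\nu_i$ be the average of the invariant probability measures on the orbits selected by the $i$-th string. Testing against the distance to the support of $\nu_j$ gives $\dist(\nu_i,\nu_j)\ge\eps_l/4$ for $i\neq j$. Thus the measures
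$$
\mu_i=\theta\nu_i+(1-\theta)\delta_P
$$
satisfy part~1, with $c_0=\theta c_1/16$.

\subsection{Construction of a trap}
Fix $i$. Let $u_m$ be the word obtained by writing, one after the other, the words of length $nl$ of the selected orbits, each repeated $m$ times. Put
$$
W=0^{|u_m|}\,u_m\,0^{m'},\qquad m'=2H|u_m| .
$$
By the hyperbolicity of the horseshoe, the empirical measures of the orbit segments with itinerary $W$ converge uniformly to $\mu_i$ as $m\to\infty$. Along such a segment, distances are expanded by at most $\Lambda=11^{m'}(20K)^{2|u_m|}$. Its endpoint lies within $4(2\cdot10^{-4})^{m'}$ of $W^u_{loc}(P)$. Since $11^3\cdot2\cdot10^{-4}<\frac13$, the choice of $H$ makes this distance at most $4\Lambda^{-3}$.

\partn{1} On the orbit of tangency take points $p^-\in W^u_{loc}(P)$ and $p^+=f^{n_0}(p^-)\in W^s_{loc}(P)$ in the interior of $B$. Let $x^-$ be the abscissa of $p^-$. Pulling back $B\cap\{x=x^-\}$ along $W$ gives a graph $x=X_m(a,Y)$ of small slope over $[-2,2]\times Z$.

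The functions $X_m$ are bounded in $C^\infty$. In fact, order the derivatives by total degree and then by degree in $a$. As $x$ is expanded and $Y$ is contracted, at each pull back a derivative is multiplied by a factor less than $\frac12$, up to terms bounded by the preceding derivatives. Since $W$ starts with many zeros, $X_m\to X_\infty$ uniformly, and hence in $C^\infty$. So the maps
$$
S_m(x,Y)=(x+X_m(Y)-X_\infty(Y),\,Y)
$$
converge to the identity.

The orbit of tangency is not contained in the horseshoe. So one of its points between $p^-$ and $p^+$ lies outside $B_0\cup B_1\cup\dots\cup B_K$. Modify $f$ near that point so that the new map $g$ satisfies $g^{n_0}=S_m\circ f^{n_0}$ on a fixed neighborhood of $p^-$. This perturbation tends to $0$ over a fixed ball of parameters. It preserves the horseshoe and $\pL$. Its support can be taken disjoint from~\eqref{e-protected}, so it preserves $\pR_C$.

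\partn{2} Let $T$ be the set of points of $B$ with itinerary $W$ whose image by $g^{|W|}$ has abscissa within $\Lambda^{-3/2}$ of $x^-$. The curve $g^{n_0}(W^u_{loc}(P))$ is tangent to the graph of $X_m$ at $g^{n_0}(p^-)$. So for $q=|W|+n_0$, the set $g^q(T)$ lies near $p^+$ and within $O(\Lambda^{-3})$ of this graph.

The orbits of points of the graph near $p^+$ stay a definite distance inside the slabs prescribed by $W$. Hence the points of $g^q(T)$ follow $W$ too, and end with abscissa within $O(\Lambda^{-2})$ of $x^-$. For large $m$ this gives $g^q(T)\subset\interior T$. The graph of $X_m$ crosses $W^u_{loc}(P)$ at an interior point of $T$. Since $n_0$ is fixed, $T$ is a $(\mu_i,\delta_l)$-trap for large $m$. \qed

\section{High emergence}\label{s-emergence}
It remains to send the volume of the reservoir to the traps, and to run the Baire argument.

\subsection{Proof of Proposition~\ref{p-sharing}}
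Take the linear chart at $P$ disjoint from a small neighborhood $O$ of $\hat c([-1,1])$ as in condition~3 of Definition~\ref{d-reservoir}. The interior of each trap meets $W^u(P)$. So in this chart there are points $(\xi_i,0)$, with neighborhoods $O_i$, such that $O_i$ lies in the basin of the $i$-th trap for all maps close to $f_{a_0}$.

Choose disjoint closed intervals $I_1,\dots,I_N\subset[0.6,0.9]$ of length $1/(4N)$. Let $\xi$ be a smooth function supported in $(\frac12,1)$ and equal to $\xi_i$ on $I_i$. For some $j_0$ the arc $f^{j_0}\hat c([\frac12,1])$ lies in the chart, where we write it as $(0,Y(t))$. Put
$$
\tilde c(t)=f^{-j_0}(\sigma^{-m}\xi(t),Y(t))\qquad\text{for }t\in[\tfrac12,1],
$$
and $\tilde c=\hat c$ elsewhere. Then $\tilde c\to\hat c$ in $C^\infty$ as $m\to\infty$, over a fixed closed ball of parameters. For $t\in I_i$ and large $m$,
$$
f^{j_0+m}(\tilde c(t))=(\xi_i,A^mY(t))\in O_i,
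$$
and the intermediate iterates avoid $O$. The same holds on a neighborhood $O_i'$ of $\tilde c(I_i)$, whose size depends on $m$.

For small $s>0$, move the arc $\hat c\circ\varphi_0$ to $\tilde c\circ\varphi_s$, both defined on $[-1,\frac14]$, with support in $O$. Call the new family $g$. It tends to $f$ as $m\to\infty$ and $s\to0$. The set $O'_i$ does not depend on $s$, and it lies in the basin of the $i$-th trap of $g$. Moreover $g^q\circ\tilde c=\tilde c\circ\varphi_s$ on $[-1,\frac14]$.

Take an embedding $\tilde\Theta$ that is $C^2$ close to $\Theta$ and satisfies $\tilde\Theta(\cdot,0)=\tilde c$. Lemma~\ref{l-transit} applies to $\tilde\Theta^{-1}g^q\tilde\Theta$, with the constant $C$. Given $m$, choose $s$ so small that $\tilde\Theta(I_i\times\{|u|\le2^{-j_s}\})\subset O_i'$ for every $i$. Then each basin has volume at least $V_0/(4CN)$. We can take $V=V_0/(5C)$. \qed

\subsection{Proof of the Main Theorem}\label{ss-main}
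For $j\ge1$, let $\sG_j$ be the $C^1$ interior of the set of $f\in\sU$ such that $\cE_f(\eps)>\exp(\eps^{-d})$ for some $\eps<1/j$.

\partn{1} Fix $V>0$. Suppose that for each $i\le N$ the map $f$ has a $(\mu_i,\delta_l)$-trap whose basin has volume larger than $V/N$. This is an open condition. The basins are disjoint, because the $\mu_i$ are $4\delta_l$ apart.

Take any collection of at most $N/2$ probability measures. Each of them is at distance less than $2\delta_l$ from at most one $\mu_i$. So at least $N/2$ of the $\mu_i$ are at distance at least $2\delta_l$ from the whole collection. For $p$ in the corresponding basins, the lower limit of the distance from $\mathbf e_m(p)$ to the collection is at least $\delta_l$. By Fatou's lemma, the upper limit in the definition of emergence is at least $V\delta_l/2$. Hence
$$
\cE_f(V\delta_l/3)>N/2\ge\tfrac12\exp\big(K^{nl}/(20nl)\big).
$$
By~\eqref{e-K}, it follows that $f\in\sG_j$ if $l$ is large in terms of $V$ and $j$.

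\partn{2} Let $\mathscr F_j$ be the set of families for which $\{a\mid f_a\in\sG_j\}$ has measure larger than $1-1/j$. By inner regularity, $\mathscr F_j$ is $C^1$ open. We show that every $C^\infty$ family is approximated by elements of $\mathscr F_j$ in the $C^r$ topology, for every finite $r\ge2$.

By Theorem~\ref{t-tangencies} and Proposition~\ref{p-reservoir}, after a small perturbation $\pL+\pR$ holds on a set of measure larger than $1-1/j$. Then the same is true of $\pL+\pR_C$ for some $C$. Let $V$ be given by Proposition~\ref{p-sharing}, and choose $l$ as in part~1. For $i=1,\dots,N$ in turn, apply part~2 of Theorem~\ref{t-tangencies} and then part~2 of Proposition~\ref{p-traps}. The traps already built are kept, since their existence is an open condition. Finally apply Proposition~\ref{p-sharing}. Each of these finitely many perturbations is arbitrarily small and loses an arbitrarily small measure of parameters. By part~1, the resulting family belongs to $\mathscr F_j$.

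\partn{3} Smooth families are dense among $C^r$ families. So $\mathscr F_j$ is open and dense in the $C^r$ topology for every $r\in\{1,\dots,\infty\}$, and $\bigcap_j\mathscr F_j$ is residual. The sets $\sG_j$ decrease with $j$. Hence, for a family in this intersection, $f_a$ belongs to every $\sG_j$ for almost every $a$. For these parameters the order of emergence of $f_a$ is at least $d$. \qed

\begin{thebibliography}{BKR}

\bibitem[BKR]{BKR} R.~Bam\'on, J.~Kiwi and J.~Rivera-Letelier, \emph{Wild Lorenz like attractors}, arXiv:math/0508045.

\bibitem[B1]{B1} P.~Berger, \emph{Generic family with robustly infinitely many sinks}, Invent. Math. \textbf{205} (2016); arXiv:1411.6441.

\bibitem[B2]{B2} P.~Berger, \emph{Emergence and non-typicality of the finiteness of the attractors in many topologies}, Proc. Steklov Inst. Math. \textbf{297} (2017); arXiv:1609.08803.

\bibitem[B3]{B3} P.~Berger, \emph{Generic family displaying robustly a fast growth of the number of periodic points}, Acta Math. \textbf{227} (2021); arXiv:1701.02393.

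\bibitem[B4]{B4} P.~Berger, \emph{Complexities of differentiable dynamical systems}, J. Math. Phys. \textbf{61} (2020); arXiv:1910.11635.

\bibitem[B5]{B5} P.~Berger, \emph{Emergence in dynamical systems}, arXiv:2609.28264.

\bibitem[BBi]{BBi} P.~Berger and S.~Biebler, \emph{Emergence of wandering stable components}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[BBo]{BBo} P.~Berger and J.~Bochi, \emph{On emergence and complexity of ergodic decompositions}, Adv. Math. \textbf{390} (2021); arXiv:1901.03300.

\bibitem[BCP]{BCP} P.~Berger, S.~Crovisier and E.~Pujals, \emph{Germ-typicality of the coexistence of infinitely many sinks}, arXiv:2103.16697.

\bibitem[BT]{BT} P.~Berger and D.~Turaev, \emph{On Kolmogorov-typical properties of symplectic dynamics}, preprint, 2025.

\bibitem[BD]{BD} C.~Bonatti and L.~J.~D\'{\i}az, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. \textbf{143} (1996).

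\bibitem[GTS]{GTS} S.~Gonchenko, D.~Turaev and L.~Shilnikov, \emph{Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps}, Nonlinearity \textbf{20} (2007).

\bibitem[IS]{IS} Yu.~Ilyashenko and I.~Shilin, \emph{Attractors and skew products}, in: Modern theory of dynamical systems, Contemp. Math. \textbf{692} (2017).

\bibitem[KNS]{KNS} S.~Kiriki, Y.~Nakano and T.~Soma, \emph{Emergence via non-existence of averages}, arXiv:1904.03424.

\bibitem[MT]{MT} D.~Mints and D.~Turaev, \emph{High order tangencies, paratangencies, and universal dynamics}, arXiv:2611.29561.

\bibitem[N]{N} S.~Newhouse, \emph{Diffeomorphisms with infinitely many sinks}, Topology \textbf{13} (1974).

\end{thebibliography}
\end{document}
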